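# HECKE EIGENVALUES AT PRIME LEVEL: MOD ℓ ASPECTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a prime ℓ and an even weight. We prove that the Hecke eigenvalues modulo ℓ of the newforms of prime level N become Zariski dense as N grows outside a set of primes of density zero. That is, no given non-zero polynomial in the operators T_q, with q odd, vanishes on all of them. In particular, the residue degrees at ℓ of newforms of prime level and trivial character are unbounded, and the largest one tends to infinity for almost all N. We also give lower bounds at an individual level, under a condition on one class number. The method is to find Hecke operators whose traces, modulo ℓ, single out one term of Eichler's formula.

*Mathematics Subject Classification:* 11F33, 11F72, 11F80, 11R29.
*Key words:* congruences, residue degrees, trace formula, class numbers.

## 1. Introduction

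How large are the finite fields generated by the Hecke eigenvalues, modulo a fixed prime ℓ, of newforms of prime level? We have three aims:

(i) to show that these fields have unbounded degree, for every ℓ and every even weight;

(ii) to show, more precisely, that for almost all prime levels the eigenvalues satisfy no prescribed algebraic relation;

(iii) to bound from below the number of distinct eigenvalues at a given level.

In characteristic zero the corresponding questions are answered by Serre's equidistribution theorem [Se], with quantitative versions in [MuSi] and [BPR]. Those arguments are archimedean and say nothing about reduction modulo ℓ. Large residue fields have been produced in two ways. One may impose a supercuspidal local type, as in Wiese [Wie] and Dieulefait–Wiese [DiWi], which makes the level divisible by a square. For ℓ = 2 one may use dihedral representations, as in Lipnowski–Schaeffer [LiSc]. For odd ℓ, prime level and trivial character, neither construction is available. Mohyla and Wiese [MoWi] studied the growth of the residue degrees at prime level experimentally. As far as we know, even their unboundedness had not been proved for odd ℓ.

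Reducing a trace formula modulo ℓ in order to study class numbers goes back to Hartung [Ha], and was developed by Horie [Ho] and Wiles [Wil]. We go in the opposite direction, from class numbers to eigenvalues. Our input on class numbers is a theorem of Beckwith, Raum and Richter [BRR].

Here are the precise statements. Fix a prime of $\overline{\mathbf Z}$ above ℓ, and write $\bar a_n(f)\in\overline{\mathbf F}_\ell$ for the reduction of the n-th eigenvalue of a newform f. The phrase *almost all N* means all primes N outside a set of natural density zero among the primes.

**Theorem A.** *Let ℓ be a prime, k ≥ 2 an even integer, and $q_1,\dots,q_s$ distinct odd primes. Let $\Theta\in\overline{\mathbf F}_\ell[X_1,\dots,X_s]$ be non-zero. For almost all N, each of the two Atkin–Lehner eigenspaces of $S_k(\Gamma_0(N))$ contains a newform f with*
$$\Theta\bigl(\bar a_{q_1}(f),\dots,\bar a_{q_s}(f)\bigr)\neq0 .$$

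It has the following consequences, for any fixed B.

* For every odd prime q and almost all N, some newform of weight k and level N has $[\mathbf F_\ell(\bar a_q(f)):\mathbf F_\ell]>B$. See 6.1.
* For odd ℓ and almost all N, there is a Galois extension of **Q**, unramified outside ℓN, with group $\mathrm{PSL}_2(\mathbf F_{\ell^d})$ or $\mathrm{PGL}_2(\mathbf F_{\ell^d})$ for some d > B. See 6.2.

At an individual level we prove the following bound, which is uniform in ℓ.

**Theorem B.** *There is an absolute constant c > 0 with the following property. Let N ≥ 5 and ℓ ≥ 5 be primes. Let −Nm be an odd negative fundamental discriminant whose class number is prime to ℓ, and let q ≠ ℓ be a prime that splits in $\mathbf Q(\sqrt{-Nm})$. Then $T_q$ has at least*
$$c\,\frac{\log (N/m)}{\log q}-4$$
*distinct eigenvalues modulo ℓ on $S_2(\Gamma_0(N))$.*

The same method bounds the number of systems of eigenvalues; see 7.3 and 7.4.

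These results fall short of the expected statement that the largest residue degree tends to infinity along *all* primes N. Theorem A allows an exceptional set, and we cannot verify the hypothesis of Theorem B for every N. Section 9 explains what is missing.

**Contents.**

1. Introduction.
2. Notations.
3. The trace formula.
4. The operators Δ(n).
5. Isolating a discriminant.
6. Applications to residue degrees.
7. The operator U and individual levels.
8. Numerical examples.
9. Comments regarding the exceptional levels.

## 2. Notations

**2.1 Hecke operators.** Fix an even integer k ≥ 2. Let **T** be the polynomial ring over **Z** in symbols $T_q$, one for each prime q. It has a basis $\{T_n\}_{n\ge1}$ with
$$T_jT_n=\sum_{i\mid (j,n)}i^{k-1}\,T_{jn/i^2}.\tag{2.1.1}$$
For a prime N ≥ 5, let

* V(N) be the space spanned by the newforms of weight k on $\Gamma_0(N)$, together with the Eisenstein series of level N if k = 2;
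* U be the Hecke operator at N on V(N), so that $U^2=N^{k-2}$;
* $V^\pm(N)$ be the eigenspace on which $U=\pm N^{k/2-1}$.

On newforms the $V^\pm(N)$ are the two Atkin–Lehner eigenspaces. The $T_n$ with N ∤ n act on $V^\pm(N)$. They are simultaneously diagonalizable, and their eigenvalues are algebraic integers. On the Eisenstein series $T_q$ acts by q + 1.

**2.2 Class numbers.** For D > 0 with D ≡ 0, 3 mod 4, let H(D) be the Hurwitz class number. It is the sum of $2h(\mathcal O)/\#\mathcal O^*$ over the orders $\mathcal O$ containing the order of discriminant −D. It is an integer unless D is a square or three times a square.

Let $K=\mathbf Q(\sqrt{-D})$, let $\chi_K$ be its quadratic character, and let $N^\nu$ be the exact power of N dividing the conductor of −D. Put
$$H_N(D)=\tfrac12\bigl(1-\chi_K(N)\bigr)\,H(D/N^{2\nu}),\qquad H_N(0)=\frac{N-1}{24}.$$
Both H and $H_N$ are taken to be zero at every argument that is not a non-negative integer congruent to 0 or 3 modulo 4.

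For every prime q and every D > 0 with D ≡ 0, 3 mod 4, the class number formula for orders gives
$$H(q^2D)+\Bigl(\frac{-D}{q}\Bigr)H(D)+q\,H(D/q^2)=(q+1)H(D),\tag{2.2.1}$$
where the symbol is Kronecker's. For q ≠ N the same relation follows for $H_N$, and it holds for $H_N$ at D = 0 as well.

**2.3 The polynomials P.** Put $P(t,n)=\sum_{i=0}^{k-2}\rho^i\bar\rho^{\,k-2-i}$, where $\rho,\bar\rho$ are the roots of $X^2-tX+n$. Then $P\in\mathbf Z[t,n]$ is even in t, and
$$P(qt,q^2n)=q^{k-2}P(t,n),\qquad P(t,n)\equiv t^{k-2}\pmod n.\tag{2.3.1}$$

## 3. The trace formula

**3.1 Definition.** For a finite set S of primes and an integer n ≥ 1, let
$$O_S(n)=\sum_{t}P(t,n)\,H_N(4n-t^2),$$
where t runs over the integers divisible by no prime of S.

**3.2 Theorem** (Eichler). *For N ∤ n and e ∈ {0, 1} we have*
$$\mathrm{Tr}\bigl(U^eT_n\mid V(N)\bigr)=O_\emptyset(N^en).$$

This is the trace formula for the Brandt matrices of the quaternion algebra ramified at N and ∞, combined with the solution of the basis problem. See [Ei], and [Gr, Prop. 1.9 and §5] for this form of it in weight 2.

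**3.3 Lemma.** *Let S be non-empty, with N ∉ S, and let N ∤ x.*

1. *If 4x < N, then $O_S(Nx)=0$.*
2. *If N < 4x < 4N and k = 2, then $O_S(Nx)=H\bigl(N(4x-N)\bigr)$.*

*Proof:* If N ∤ t, then $t^2-4Nx$ is a non-zero square modulo N, so the corresponding term vanishes. Otherwise t = Nu, and u ≠ 0 because S is non-empty. The argument of $H_N$ is then $N(4x-Nu^2)$.

In case 1 this argument is always negative. In case 2 it is non-negative only for u = ±1, and then N divides it exactly once. Each of these two terms equals $\frac12H(N(4x-N))$. ∎

## 4. The operators Δ(n)

In this section we remove from the trace formula the terms in which t is divisible by a prime of S. Fix a finite set S of primes with N ∉ S, and let R be their product.

**4.1 Lemma.** *Let q ≠ N be a prime not in the finite set S′. Put S″ = S′ ∪ {q} and $\kappa=q^{k-2}$. If $q^4\mid n$, then*
$$O_{S'}(n)-(q+1)\kappa\,O_{S'}(n/q^2)+q\kappa^2\,O_{S'}(n/q^4)=O_{S''}(n)-\kappa\,O_{S''}(n/q^2).$$

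*Proof:* Put $D_t=4n/q^2-t^2$. By (2.3.1),
$$O_{S'}(n)-O_{S''}(n)=\kappa\sum_tP(t,n/q^2)\,H_N(q^2D_t),$$
the sum being over t prime to S′. Apply (2.2.1) to each term.

If q ∤ t, then $-D_t\equiv t^2 \bmod 4q^2$. So the Kronecker symbol is 1, and $H_N(D_t/q^2)=0$.

If t = qu, the symbol is 0. Moreover $D_t/q^2=4n/q^4-u^2$ and $P(t,n/q^2)=\kappa P(u,n/q^4)$.

Hence the right hand side equals
$$\kappa(q+1)\,O_{S'}(n/q^2)-\kappa\,O_{S''}(n/q^2)-q\kappa^2\,O_{S'}(n/q^4).\qquad∎$$

**4.2 Definition.** Define integers $\delta_d$ by
$$\sum_d\delta_d\,d^{-z}=\prod_{q\in S}\bigl(1-(q+1)q^{k-2}q^{-2z}+q^{2k-3}q^{-4z}\bigr).$$
For n divisible by $R^4$, put $\Delta(n)=\sum_d\delta_d\,T_{n/d}\in\mathbf T$.

**4.3 Corollary.** *For $R^4\mid n$, N ∤ n and e ∈ {0, 1},*
$$\mathrm{Tr}\bigl(U^e\Delta(n)\mid V(N)\bigr)=\sum_{d\mid R}\mu(d)\,d^{k-2}\,O_S(N^en/d^2).$$

*Proof:* Start from 3.2 and apply 4.1 to the primes of S one after the other. ∎

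**4.4 Proposition.** *Let $\Theta=\sum_{j\le a}c_jT_j\in\mathbf T$, with $c_a\ne0$, and suppose that every j with $c_j\neq0$ divides $R^{g}$. Put $b=aR^{g+4}$. There are a finite set $\mathcal R$ of rational numbers r with 0 < r < 1 and integers $\gamma_r$, all independent of N, with the following property.*

*For every positive multiple n of b, each rn is an integer divisible by $R^2$. If moreover N ∤ n and e ∈ {0, 1}, then*
$$\mathrm{Tr}\bigl(U^e\,\Theta\,\Delta(n/a)\mid V(N)\bigr)=c_a\,O_S(N^en)+\sum_{r\in\mathcal R}\gamma_r\,O_S(N^ern).$$
*If S = {q}, then every $r\in\mathcal R$ is at most 1/q.*

*Proof:* Put $n_0=n/a$. Every index occurring in $\Delta(n_0)$ is divisible by $R^g$, and hence by j. So (2.1.1) gives
$$T_j\,\Delta(n_0)=\sum_{i\mid j}i^{k-1}\Delta(jn_0/i^2),$$
and each $jn_0/i^2$ is divisible by $R^4$.

By 4.3, the trace is therefore an integral combination of the numbers $O_S(N^ern)$ with
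$$r=\frac{j}{a\,i^2d^2},\qquad j\le a,\quad i\mid j,\quad d\mid R.$$
The coefficients do not depend on n or N. We have r = 1 only for j = a and i = d = 1, and then the coefficient is $c_a$. In all other cases r < 1. If S = {q}, each r is a power of q. ∎

## 5. Isolating a discriminant

Throughout this section S contains ℓ, and all its other elements are odd. Let $\mathcal D$ be the set of D > 0 with D ≡ 0, 3 mod 4 and $\bigl(\frac{-D}{q}\bigr)=1$ for every q ∈ S.

**5.1 Theorem** (Beckwith–Raum–Richter [BRR]). *Let ℓ be an odd prime and $S_+$ a finite set of odd primes. There is an imaginary quadratic field that splits at every prime of $S_+$ and has class number prime to ℓ.*

**5.2 Definition.** A prime p ≥ 5 is *useful* if there is $D\in\mathcal D$ such that $\mathrm{val}_p(D)$ is odd and ℓ ∤ H(D). Note that H(D) is an integer whenever $\mathrm{val}_p(D)$ is odd.

**5.3 Lemma.** *There are infinitely many useful primes.*

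*Proof:* For ℓ = 2, every prime p ≡ −1 mod 8R lies in $\mathcal D$, and H(p) is odd by genus theory.

Let ℓ be odd. Given finitely many imaginary quadratic fields, choose an odd prime inert in all of them, and apply 5.1 to S together with this prime. The resulting field is not one of the given ones. Hence there are infinitely many fundamental discriminants −D with $D\in\mathcal D$ and class number prime to ℓ. Infinitely many primes divide them, and each such prime p ≥ 5 is useful. ∎

**5.4 The functions Ψ.** Let Θ be as in 4.4, with $\ell\nmid c_a$. Write $\gamma_1=c_a$. Consider vectors of signs $\varepsilon=(\varepsilon_{-1},\varepsilon_2,\varepsilon_3,\varepsilon_5,\dots)$, indexed by −1 and the primes. Extend each such vector to a completely multiplicative function on the non-zero integers. For a positive multiple n of b define
$$\Psi_n(\varepsilon)=\sum_{r\in\mathcal R\cup\{1\}}\gamma_r\sum_{t}P(t,rn)\,\frac{1-\varepsilon(t^2-4rn)}{2}\,H(4rn-t^2).$$
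Here t runs over the *positive* integers prime to R with $t^2<4rn$.

Since $R^2\mid rn$, every argument $4rn-t^2$ belongs to $\mathcal D$. The function $\Psi_n$ depends only on $\varepsilon_{-1}$ and the $\varepsilon_p$ with p < 4n. Let $\varepsilon^N$ be the vector of Legendre symbols $\bigl(\frac{\cdot}{N}\bigr)$; its entry at N will play no role.

**5.5 Lemma.** *If N > 4n, then*
$$\mathrm{Tr}\bigl(\Theta\,\Delta(n/a)\mid V^\pm(N)\bigr)=\Psi_n(\varepsilon^N).$$

*Proof:* The projector onto $V^\pm(N)$ is $\frac12(1\pm N^{1-k/2}U)$. By 4.4 and 3.3(1), the trace of $U\Theta\Delta(n/a)$ on V(N) is zero. So the trace we want is half the right hand side of 4.4 for e = 0.

In that expression t is prime to R. Hence t ≠ 0 and $4rn-t^2\ne0$, and the terms t and −t agree. Finally, for 0 < D < N we have $H_N(D)=\frac12\bigl(1-\varepsilon^N(-D)\bigr)H(D)$. ∎

**5.6 Proposition.** *For every sufficiently large useful prime p there is a positive multiple n of b, with 4n > p, that has the following property. If ε and ε′ differ only in the entry at p, then $\Psi_n(\varepsilon)-\Psi_n(\varepsilon')$ is an integer prime to ℓ.*

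*Proof:* Let D be the *smallest* element of $\mathcal D$ such that $\mathrm{val}_p(D)$ is odd and ℓ ∤ H(D). Then D ≥ p.

All prime factors of b lie in S, so −D is a square modulo 4b. Choose $t_0$ with
$$0<t_0\le2b,\qquad t_0^2\equiv-D\pmod{4b},$$
and put $n=(D+t_0^2)/4$. Then b divides n, and $t_0$ is prime to R.

Changing $\varepsilon_p$ affects only the terms of $\Psi_n$ whose argument $D'=4rn-t^2$ has odd valuation at p. Such a term changes by the integer $\pm\gamma_rP(t,rn)H(D')$. We claim that D′ < D for each of these terms, except for $(r,t)=(1,t_0)$.

* Suppose r < 1. Then $D'<r(D+4b^2)$. This is less than D for p large, because D ≥ p and $\mathcal R$ is finite.
* Suppose r = 1. Then p divides both D and D′, so $t\equiv\pm t_0 \bmod p$. If p > 4b and $t\ne t_0$, this forces $t>t_0$, and hence D′ < D.

By the minimality of D, all these terms change by multiples of ℓ. The remaining term changes by $\pm c_aP(t_0,n)H(D)$. As ℓ ∈ S, we have ℓ | n and $\ell\nmid t_0$. So $P(t_0,n)\equiv t_0^{k-2}\not\equiv0 \bmod \ell$ by (2.3.1). ∎

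**5.7 Proof of Theorem A.** View Θ as an element of $\mathbf T\otimes\overline{\mathbf F}_\ell$. It is enough to prove the theorem for a non-zero multiple of Θ. Multiplying by its Galois conjugates, we may assume that Θ has coefficients in $\mathbf F_\ell$. Multiplying further by $T_3-4$, we may assume that it vanishes on the Eisenstein series when k = 2.

Lift Θ to $\sum_{j\le a} c_jT_j\in\mathbf T$ with $0\le c_j<\ell$ and $c_a\ne0$. Let S consist of ℓ and the primes dividing the indices j that occur. We are then in the situation of 5.4.

Fix a sign ±. Call N *bad* if all eigenvalues of Θ on $V^\pm(N)$ reduce to zero in $\overline{\mathbf F}_\ell$. We must show that the bad primes have density zero.

If N > 4n is bad, then all eigenvalues of $\Theta\Delta(n/a)$ on $V^\pm(N)$ also reduce to zero. By 5.5 their sum is the rational number $\Psi_n(\varepsilon^N)$. Therefore
$$\Psi_n(\varepsilon^N)\in\ell\mathbf Z.\tag{5.7.1}$$

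Let h ≥ 1. By 5.3 we can choose large useful primes $p_1,\dots,p_h$, with corresponding integers $n_1,\dots,n_h$ from 5.6, such that $p_{i+1}>4n_i$. Then $\Psi_{n_i}$ does not depend on $\varepsilon_{p_j}$ for j > i.

Fix all entries of ε other than those at $p_1,\dots,p_h$. By 5.6, at most one value of $\varepsilon_{p_1}$ gives $\Psi_{n_1}(\varepsilon)\in\ell\mathbf Z$. Given that value, at most one value of $\varepsilon_{p_2}$ gives $\Psi_{n_2}(\varepsilon)\in\ell\mathbf Z$, and so on. Thus the h conditions hold together for at most a fraction $2^{-h}$ of the sign vectors.

Only finitely many entries of ε are involved. By quadratic reciprocity and the prime number theorem for arithmetic progressions, these entries of $\varepsilon^N$ are equidistributed as N runs over the primes. By (5.7.1), the bad primes have upper density at most $2^{-h}$. Since h is arbitrary, the theorem follows. ∎

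## 6. Applications to residue degrees

**6.1 Corollary.** *Fix ℓ, k, an odd prime q and an integer B ≥ 1. For almost all N, each Atkin–Lehner eigenspace contains a newform f with $[\mathbf F_\ell(\bar a_q(f)):\mathbf F_\ell]>B$. If ℓ is odd, f may be taken to be ordinary at ℓ.*

*Proof:* Apply Theorem A to $\prod_{i=1}^{B}(T_q^{\ell^i}-T_q)$. For the last assertion, multiply this polynomial by $T_\ell$. ∎

By a diagonal argument, there is a set of primes N of density one along which the largest residue degree at ℓ tends to infinity.

**6.2 Corollary.** *Let ℓ be odd and B ≥ 1. For almost all N there is a newform of weight k on $\Gamma_0(N)$ whose mod ℓ Galois representation has projective image $\mathrm{PSL}_2(\mathbf F_{\ell^d})$ or $\mathrm{PGL}_2(\mathbf F_{\ell^d})$ with d > B.*

*Proof:* We may take B large in terms of ℓ. Choose an odd prime q ≠ ℓ. Applying 6.1 with 2B in place of B, we obtain for almost all N a newform f such that
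$$u=\bar a_q(f)^2/q^{k-1}$$
has degree greater than B over $\mathbf F_\ell$.

Let ρ be the semisimple mod ℓ representation of f. It is unramified outside ℓN, the inertia group at N acts unipotently [Ca], and u is the value of $\mathrm{tr}^2/\det$ at a Frobenius element at q.

By Dickson's classification, the projective image is one of the following:

* a group of the stated form, for some d;
* one of $A_4$, $S_4$, $A_5$;
* cyclic or dihedral, of order prime to ℓ.

In the last case the corresponding field is unramified outside ℓ and tame at ℓ. It is then contained in the ray class field of modulus ℓ∞ of the quadratic subfield of $\mathbf Q(\zeta_\ell)$. So in the last two cases the order of the image, and hence the degree of u, is bounded in terms of ℓ. We are therefore in the first case. There $u\in\mathbf F_{\ell^d}$, so d > B. ∎

## 7. The operator U and individual levels

In this section k = 2. We now take e = 1 in the trace formula, where Lemma 3.3 leaves a single class number.

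**7.1 Proposition.** *Let q ≠ N be a prime, and suppose that $T_q$ has exactly B distinct eigenvalues modulo ℓ on V(N). Then ℓ divides H(Nm′) for every m′ with*
$$0<m'<N,\qquad m'\equiv-N\pmod{4q^{2B+4}}.$$

*Proof:* The set of eigenvalues is Galois stable. So it is the set of roots of a monic polynomial of degree B over $\mathbf F_\ell$. Let Θ be a monic lift of that polynomial, evaluated at $T_q$. Apply 4.4 with S = {q}, $a=q^B$, $b=q^{2B+4}$ and n = (N + m′)/4.

For $r\in\mathcal R$ we have 4rn ≤ (N + m′)/q < N. By 3.3,
$$\mathrm{Tr}\bigl(U\,\Theta\,\Delta(n/a)\mid V(N)\bigr)=H(Nm').$$
All eigenvalues of this operator reduce to zero in $\overline{\mathbf F}_\ell$. ∎

**7.2 Proof of Theorem B.** Let B be as in 7.1 and put $Q=4q^{2B+4}$. Since Nm ≡ 3 mod 4 and q splits, there is $s_0$ prime to Q with $ms_0^2\equiv-N \bmod Q$.

By Linnik's theorem [Li], there is an absolute constant L ≥ 1 such that every invertible class to a modulus M ≥ 2 contains a prime at most $M^L$. We choose a prime $s\equiv s_0 \bmod Q$ such that ℓ ∤ s(s+1)(s+2), as follows.

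* If $\ell>Q^L+2$, take any such prime $s\le Q^L$.
* Otherwise impose also s ≡ 1 mod ℓ. This is possible because ℓ ∤ Q, and it suffices because ℓ ≥ 5.

In both cases we may take $s\le Q^{L(L+2)}$.

As −Nm is fundamental, (2.2.1) gives
$$H(Nms^2)=\Bigl(s+1-\Bigl(\frac{-Nm}{s}\Bigr)\Bigr)H(Nm),$$
which is prime to ℓ. By 7.1 we must have $ms^2\ge N$. Hence
$$\log(N/m)\le 2L(L+2)\log Q\le 2L(L+2)(2B+6)\log q.$$
The Eisenstein series accounts for at most one of the B eigenvalues. The theorem follows with c = 1/(4L(L+2)). ∎

**7.3 Proposition.** *Let ℓ be any prime and let 2 ≤ K < N. Let A be the set of odd positive integers a ≤ K for which there is m′ with*
$$0<m'\le N/K,\qquad m'\equiv-N\pmod{64a},\qquad \ell\nmid H(Nm').$$
*Then V(N) carries at least #A distinct systems of eigenvalues modulo ℓ.*

*Proof:* Suppose not. Then some non-trivial $\overline{\mathbf F}_\ell$-linear combination of the $T_j$, for j ∈ A, vanishes on all the systems. Lift it to $\Theta=\sum c_jT_j$ over $\overline{\mathbf Z}$, lifting zero coefficients to zero. Let a be the largest index that occurs, and let m′ be as in the statement.

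Take S = {2} and n = (N + m′)/(4a), which is a multiple of 16. Since j is odd,
$$T_j\Delta(n)=\sum_{i\mid(j,n)}i\,\Delta(jn/i^2).$$
By 4.3, the trace of $U\Theta\Delta(n)$ is $c_aO_S(Nan)$ plus a combination of terms $O_S(Nx)$ with
$$4x\le(1-1/K)(N+m')<N.$$
By 3.3 the trace equals $c_aH(Nm')$, which has non-zero reduction. This is a contradiction. ∎

**7.4 Corollary.** *Let η > 0. If N is large in terms of η and $\ell>N^{3/4+\eta}$, then $S_2(\Gamma_0(N))$ carries at least $\sqrt N/16-2$ distinct systems of eigenvalues modulo ℓ. This applies in particular to ℓ = N.*

*Proof:* Take $K=\sqrt N/8$. For odd a ≤ K, the least positive m′ ≡ −N mod 64a is at most 64K = N/K. We have
$$0<H(Nm')\ll_\eta N^{3/4+\eta/2},$$
so ℓ ∤ H(Nm′) for large N. Thus A contains every odd a ≤ K. Now apply 7.3 and discard the Eisenstein system. ∎

## 8. Numerical examples

Take k = 2 and S = {2}, so that $\Delta(16)=T_{16}-3T_4+2$. This operator acts by 12 on the Eisenstein series. It acts by −8 on a newform with $a_2=-2$, and by 12 on a newform with $a_2=0$.

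**8.1 Example 1.** Let N = 11. The unique newform has $a_2=-2$, so the trace of Δ(16) is 4. On the other side of 4.3,
$$O_S(16)=2\bigl(H_{11}(63)+H_{11}(55)+H_{11}(39)+H_{11}(15)\bigr)=2(0+2+0+2)=8,$$
$$O_S(4)=2\bigl(H_{11}(15)+H_{11}(7)\bigr)=4.$$
The difference is 4, as predicted.

**8.2 Example 2.** Let N = 37. The two newforms have $(a_2,a_{37})=(-2,-1)$ and (0, 1). So the trace of UΔ(16) is 12 + 8 + 12 = 32. By 4.3 and 3.3 it should be the single class number H(37·27). Indeed, H(999) = 4H(111) = 32.

## 9. Comments regarding the exceptional levels

**9.1.** The argument of Section 5 cannot by itself remove the exceptional set. If ε is identically 1, then every $\Psi_n(\varepsilon)$ vanishes. So that argument learns nothing from small n about a level N modulo which −1 and all small primes are squares.

**9.2.** Theorem B reduces the problem for all N, in weight 2 and for ℓ ≥ 5, to a question about class numbers. Fix q ≠ ℓ. It would suffice to find, for every large prime N, an odd fundamental discriminant −Nm with m = o(N), split at q, whose class number is prime to ℓ. The Cohen–Lenstra heuristics suggest that much smaller values of m exist. We do not know how to prove this.

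**9.3.** Our results bound the number of distinct eigenvalues from below. They give no useful upper bound for the multiplicity of a given eigenvalue. In particular, we do not prove that a fixed element of $\overline{\mathbf F}_\ell$ occurs as an eigenvalue of $T_q$ with multiplicity o(N).

## References

[BRR] Beckwith, O., Raum, M., Richter, O. K.: Imaginary quadratic fields with ℓ-torsion-free class groups and specified split primes. *Int. Math. Res. Not.* (2024).

[BPR] Bettin, S., Perret-Gentil, C., Radziwiłł, M.: A note on the dimension of the largest simple Hecke submodule. *Int. Math. Res. Not.* (2021).

[Ca] Carayol, H.: Sur les représentations ℓ-adiques associées aux formes modulaires de Hilbert. *Ann. Sci. École Norm. Sup.* (4) 19 (1986), 409–468.

[DiWi] Dieulefait, L., Wiese, G.: On modular forms and the inverse Galois problem. *Trans. Amer. Math. Soc.* 363 (2011), 4569–4584.

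[Ei] Eichler, M.: The basis problem for modular forms and the traces of the Hecke operators. In *Modular functions of one variable, I*, Lecture Notes in Math. 320, Springer, 1973, 75–151.

[Gr] Gross, B. H.: Heights and the special values of L-series. In *Number theory (Montreal, 1985)*, CMS Conf. Proc. 7, 1987, 115–187.

[Ha] Hartung, P.: Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by 3. *J. Number Theory* 6 (1974), 276–278.

[Ho] Horie, K.: Trace formulae and imaginary quadratic fields. *Math. Ann.* 288 (1990), 605–612.

[Li] Linnik, Yu. V.: On the least prime in an arithmetic progression, I and II. *Mat. Sbornik* 15 (1944).

[LiSc] Lipnowski, M., Schaeffer, G. J.: Detecting large simple rational Hecke modules for Γ₀(N) via congruences. *Int. Math. Res. Not.* (2020).

[MoWi] Mohyla, M., Wiese, G.: A computational study of the asymptotic behaviour of coefficient fields of modular forms. *Publ. Math. Besançon* (2011).

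[MuSi] Murty, M. R., Sinha, K.: Effective equidistribution of eigenvalues of Hecke operators. *J. Number Theory* 129 (2009), 681–714.

[Se] Serre, J.-P.: Répartition asymptotique des valeurs propres de l'opérateur de Hecke T_p. *J. Amer. Math. Soc.* 10 (1997), 75–102.

[Wie] Wiese, G.: On projective linear groups over finite fields as Galois groups over the rational numbers. In *Modular forms on Schiermonnikoog*, Cambridge Univ. Press, 2008, 343–350.

[Wil] Wiles, A.: On class groups of imaginary quadratic fields. *J. London Math. Soc.* (2) 92 (2015), 411–426.
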